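\documentclass[10pt,a4paper,english]{scrartcl}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amsmath,amsthm,amssymb}
\usepackage{babel}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newenvironment{thmbis}[1]
  {\renewcommand{\thethm}{\ref{#1}$'$}\addtocounter{thm}{-1}\begin{thm}}
  {\end{thm}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^{n}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Pinching of convex hypersurfaces contracting by arbitrarily high powers
of curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study closed, strictly convex hypersurfaces of $\R^{n+1}$ that contract by a
power $\alpha>1$ of the mean curvature or of any other convex curvature
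function. For all $n$ and $\alpha$, and with no condition on the initial shape,
the final singularity is shown to be of type I, and the ratio of the principal
curvatures is eventually bounded in terms of $n$ and $\alpha$ alone. In
particular, all blow-up limits at the final point are smooth, compact, and
strictly convex. Under a symmetry of cohomogeneity one, they are round spheres.
\end{abstract}

\section{Introduction}

Let $n\ge2$ and $\alpha>1$. Consider closed hypersurfaces
$M_{t}\subset\R^{n+1}$ with outer normal $\nu$ and principal curvatures
$0<\kappa_{1}\le\dots\le\kappa_{n}$ whose embeddings $X(\cdot,t)$ satisfy
\begin{equation}
\langle\dot{X},\nu\rangle=-f(\kappa_{1},\dots,\kappa_{n})^{\alpha}\,.\label{eq flow}
\end{equation}
Throughout, $f$ is a \emph{convex curvature function}. By this we mean a smooth,
symmetric, convex function on $(0,\infty)^{n}$ that is homogeneous of degree
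one, has positive partial derivatives, and is normalized by $f(1,\dots,1)=1$. Up
to a constant factor, the speeds $H^{\alpha}$, $|A|^{\alpha}$, and
$\tr A^{\alpha}$ are of this form. The main example is the flow by
$H^{\alpha}$, a power of the mean curvature.

For the exponent $\alpha=1$, the ratio $\kappa_{n}/\kappa_{1}$ is controlled by
its initial values, and $M_{t}$ shrinks to a round point. This is due to Huisken
\cite{Huisken} for the mean curvature and to Andrews \cite{Andrews} for convex
$f$. For $\alpha>1$ the hypersurfaces still shrink to a point in finite time, as
was shown by Schulze \cite{Schulze-Evolution} for $H^{\alpha}$ and by Andrews,
McCoy, and Zheng \cite{AMZ} in general. The shape in which they do so has been
an open problem since \cite{Schulze-Evolution,Schulze-Convexity}; see also the
introductions of \cite{AM,LWZZ}.

The problem has two parts. The first is compactness: can the rescaled
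hypersurfaces degenerate, for instance to a cylinder, to a thin disc, or to a
body with a flat side? The second is rigidity: are non-degenerate limits round?
We settle the first part in all dimensions and for all exponents.

\begin{thm}
\label{thm intro}Let $\alpha>1$ and let $f$ be a convex curvature function. Let
$(M_{t})_{t\in[0,T)}$ be the maximal solution of (\ref{eq flow}) that starts
from an arbitrary smooth, closed, strictly convex hypersurface. Then, for all
$t$ sufficiently close to $T$,
\[
C^{-1}\le(T-t)^{\frac{1}{1+\alpha}}\,\kappa_{i}\le C\qquad\text{on }M_{t},\quad i=1,\dots,n\,,
\]
where $C$ depends only on $n$ and $\alpha$ (Theorem \ref{thm main} gives the
complete statement).
\end{thm}

We do not solve the second part in general. With Theorem \ref{thm intro} at
hand, however, it can be solved for all exponents in the presence of symmetry.

\begin{thm}
\label{thm sym}In the situation of Theorem \ref{thm intro}, suppose that $M_{0}$
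is invariant under a compact, connected group of rotations that has an orbit of
codimension one in $\Sn$, such as $SO(p)\times SO(n+1-p)$. Then $M_{t}$ shrinks
to a round point.
\end{thm}

Earlier results for $\alpha>1$ are of two kinds. Those of the first kind apply
the maximum principle to a function of the principal curvatures. This produces
gradient terms of the wrong sign and forces additional assumptions. Schulze
\cite{Schulze-Convexity} (for $H^{\alpha}$) and Andrews and McCoy \cite{AM} (for
general speeds) obtain round points if $\kappa_{n}/\kappa_{1}$ is close enough
to $1$ initially. For surfaces in $\R^{3}$ this assumption has been removed for
particular speeds, among them $H^{\alpha}$ with $\alpha\le5$ (Schulze and
Schn\"urer, appendix of \cite{Schulze-Convexity}) and $|A|^{2}$
\cite{Schnuerer}. Axially symmetric hypersurfaces are treated in \cite{LWW} for
a restricted range of powers of $\sigma_{k}$. Results of the second kind rest on
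a monotone entropy. They cover powers of the Gau\ss{} curvature \cite{AGN,BCD}
and, by recent work of Luo, Wei, Zhang, and Zhou \cite{LWZZ}, the speeds
$\sigma_{k}$ with $2\le k\le n-1$. As far as we know, the literature contains
neither inequality of Theorem \ref{thm intro} for the $H^{\alpha}$-flow of
arbitrary convex hypersurfaces if $n\ge3$ and $\alpha>1$, or if $n=2$ and
$\alpha>5$.

Our proof uses neither a preserved pinching cone nor an entropy. Write
$R=(T-t)^{1/(1+\alpha)}$. As long as $\kappa_{1}$ is small, it is almost a
supersolution of the linearized flow. The speed solves that linear equation and
should grow like $R^{-\alpha}$, whereas we only need $\kappa_{1}$ to grow like
$R^{-1}$. The two cannot be compared directly, because the speed may be very
large at the far ends of a long body. We therefore replace the speed by the
difference of two support functions. One belongs to $M_{t}$. The other belongs
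to a barrier of bounded size that lives slightly longer than $M_{t}$. The
positive part of this difference serves as a cut-off function, and it shows that
a localized, scale invariant lower bound for $\kappa_{1}$ doubles again and
again until it reaches a universal value.

Several of the tools are known. Curvature bounds localized by a moving cut-off
function are familiar from flows of complete graphs \cite{CDKL,Maurer}. The
principle that a thin convex body keeps its thickness while its rim moves
inwards goes back to Wang \cite{Wang}; see \cite{Chen} for powers of the
curvature. We also use Andrews' Harnack inequality \cite{Andrews-Harnack} and
Aleksandrov reflection in the form of Chow and Gulliver \cite{CG}. The product
of the speed and a radius of curvature, which enters the last step, appears in
\cite{BCD,LWZZ}. Theorem \ref{thm sym} combines Theorem \ref{thm intro} with
Matano's nodal argument \cite{Matano} and the classification of self-similar
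solutions by Gao, Li, and Wang \cite{GLW}.

Section \ref{sec prelim} fixes the notation and provides the evolution
equations. The barrier is constructed in Section \ref{sec barrier}. Section
\ref{sec estimates} contains the a priori estimates, and both theorems are
deduced in Section \ref{sec final}.

\section{Preliminaries\label{sec prelim}}

\subsection{The speed}

Strictly convex always means $\kappa_{1}>0$. Balls are closed, and they are
centered at the origin unless a center is indicated. A constant is called
\emph{universal} if it depends only on $n$ and $\alpha$. We write
$F=f^{\alpha}$. Symmetry, convexity, homogeneity, and monotonicity give
\begin{equation}
\frac{\kappa_{n}}{n}\le\frac{H}{n}\le f(\kappa)\le\kappa_{n}\,,\qquad f(\kappa_{1}+\delta,\dots,\kappa_{n}+\delta)\le f(\kappa)+\delta\quad(\delta\ge0)\,.\label{eq f}
\end{equation}
Regarded as functions of a positive definite symmetric matrix $b$, both $f$ and
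$F$ are convex and increasing. For a positive definite matrix $r$ we set
\[
F[r]\coloneqq f(r^{-1})^{\alpha}\,.
\]
The function $f(b)$ is a supremum of linear functions $\tr(Pb)$ with $P>0$. By
the Cauchy--Schwarz inequality,
$1/\tr(Pr^{-1})=\min\{\tr(Y^{\mathsf T}rY):\tr(P^{1/2}Y)=1\}$, which is concave
in $r$. Hence $f_{*}(r)\coloneqq1/f(r^{-1})$ is concave; one says that $f$ is
inverse concave. It follows that $F[r]=f_{*}(r)^{-\alpha}$ is convex in $r$. It
is also decreasing and homogeneous of degree $-\alpha$.

By (\ref{eq f}), $f_{*}$ vanishes on the boundary of the positive cone. If
$f_{*}$ is concave and vanishes there, every smooth, closed, strictly convex
hypersurface has a unique smooth, strictly convex evolution by (\ref{eq flow}),
which shrinks to a point at a finite time $T$ \cite{AMZ}. We take this point as
the origin, denote the convex body bounded by $M_{t}$ by $K_{t}$, and put
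\[
R(t)\coloneqq(T-t)^{\frac{1}{1+\alpha}}\,.
\]
A sphere of radius $\varrho$ lives for the time $\varrho^{1+\alpha}/(1+\alpha)$.
By comparison,
\begin{equation}
K_{t}\text{ contains no ball of radius }2R(t)\,.\label{eq no ball}
\end{equation}

\subsection{Parametrization and scaling}

We parametrize by the normal $\nu\in\Sn$. Let $\bar g$ and $\nabla$ be the
metric and the connection of $\Sn$, and let
$s(\nu,t)=\max_{x\in K_{t}}\langle x,\nu\rangle>0$ be the support function. The
point of $M_{t}$ with normal $\nu$ is $X=s\,\nu+\nabla s$. The tensor
$r=\nabla^{2}s+s\,\bar g$ has the eigenvalues $1/\kappa_{i}$, and
(\ref{eq flow}) becomes
\begin{equation}
\partial_{t}s=-F[r]\,.\label{eq flow s}
\end{equation}
A \emph{barrier} is a smooth function $\tilde s(\nu,t)$ with
$\tilde r\coloneqq\nabla^{2}\tilde s+\tilde s\,\bar g>0$ and
$\partial_{t}\tilde s\le-F[\tilde r]$.

We call a solution \emph{normalized} if it is defined at least for $t\in[-1,1)$
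and shrinks to the origin at time $1$. For $t_{0}\in[T/2,T)$ the bodies
$R(t_{0})^{-1}K_{t_{0}+t\,(T-t_{0})}$ form a normalized solution, the
\emph{rescaling at $t_{0}$}.

For inverse concave $f$ and a solution that starts at time $0$, the Harnack
inequality \cite{Andrews-Harnack} (see also \cite{AMZ}) states that
$t^{\alpha/(1+\alpha)}F(\nu,t)$ is non-decreasing in $t$ for each fixed $\nu$. A
normalized solution therefore satisfies
\begin{equation}
F(\nu,t)\le2F(\nu,t')\qquad\text{for }0\le t\le t'<1\,.\label{eq harnack}
\end{equation}
Since $s(\nu,t)=\int_{t}^{1}F(\nu,t')\,\mathrm{d}t'$, this implies, for
$0\le t<1$,
\begin{equation}
F\le\frac{2s}{1-t}\qquad\text{and, by integration,}\qquad K_{t}\supset(1-t)^{2}K_{0}\,.\label{eq F s}
\end{equation}

\subsection{Evolution equations}

Along a solution, let $\Phi^{kl}=-\partial F[r]/\partial r_{kl}$. This tensor is
positive definite and satisfies $\Phi^{kl}r_{kl}=\alpha F$. The linearization of
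(\ref{eq flow s}) is
\[
\LL\varphi\coloneqq\partial_{t}\varphi-\Phi^{kl}\left(\nabla_{k}\nabla_{l}\varphi+\varphi\,\bar g_{kl}\right).
\]

\begin{lem}
\label{lem evol}The following hold along a solution of (\ref{eq flow s}).
\begin{enumerate}
\item[(i)] $\LL F=0$.
\item[(ii)] $\LL(\tilde s-s)\le0$ for every barrier $\tilde s$.
\item[(iii)] Let $\varphi$ be smooth with $\varphi\le\kappa_{1}$ on
$\Sn\times[t_{1},t_{2}]$, $t_{1}<t_{2}$, and with equality at $(\nu_{0},t_{2})$.
Then $\LL\varphi\ge-(\alpha-1)\,F\varphi^{2}$ at $(\nu_{0},t_{2})$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) is the time derivative of (\ref{eq flow s}). The convexity of
$F[\cdot]$ gives (ii):
\[
\LL(\tilde s-s)\le-F[\tilde r]+F[r]-\Phi^{kl}(\tilde r_{kl}-r_{kl})\le0\,.
\]

For (iii), let $b=r^{-1}$ and choose an orthonormal frame at $\nu_{0}$ in which
$b(\nu_{0},t_{2})$ is diagonal with $b_{11}=\kappa_{1}$. We differentiate
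$b=r^{-1}$ and use $\partial_{t}r=-\nabla^{2}F-F\bar g$. At $(\nu_{0},t_{2})$
this gives
\[
\partial_{t}b_{11}-\Phi^{kl}\nabla_{k}\nabla_{l}b_{11}=\kappa_{1}^{2}\left(\nabla_{1}\nabla_{1}F+F+\Phi^{kl}\nabla_{k}\nabla_{l}r_{11}-2\,\Phi^{kl}b^{pq}\,\nabla_{k}r_{1p}\nabla_{l}r_{1q}\right).
\]
Because $F$ is a convex function of $b$, and
$\Phi=b\,\frac{\partial F}{\partial b}\,b$, we have
\[
\nabla_{1}\nabla_{1}F\ge\frac{\partial F}{\partial b_{kl}}\,\nabla_{1}\nabla_{1}b_{kl}=-\Phi^{kl}\nabla_{1}\nabla_{1}r_{kl}+2\,\Phi^{kl}b^{pq}\,\nabla_{1}r_{kp}\nabla_{1}r_{lq}\,.
\]
The tensor $\nabla r$ is totally symmetric, so the two quadratic terms cancel.
Commuting derivatives on $\Sn$ yields
$\Phi^{kl}(\nabla_{k}\nabla_{l}r_{11}-\nabla_{1}\nabla_{1}r_{kl})=r_{11}\tr\Phi-\alpha F$.
Hence
\[
\partial_{t}b_{11}-\Phi^{kl}\nabla_{k}\nabla_{l}b_{11}-b_{11}\tr\Phi\ge-(\alpha-1)\,F\kappa_{1}^{2}\,.
\]
Extend $e_{1}$ by parallel transport along geodesics from $\nu_{0}$. Then
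$b(e_{1},e_{1})-\varphi$ is non-negative for $t\le t_{2}$ and vanishes at
$(\nu_{0},t_{2})$. Thus $\LL\varphi\ge\LL\big(b(e_{1},e_{1})\big)$ there, and
(iii) follows.
\end{proof}

\section{Auxiliary barriers\label{sec barrier}}

We need a barrier that exceeds a normalized solution only by $O(\eps)$ at time
$0$ and outlives it by a time of order $\eps$. A Minkowski combination of a
delayed copy of the solution with a shrinking ball has both properties. However,
it is as long as $K_{0}$, and we have no bound on that length yet. For this
reason we first compress the delayed copy radially into a ball. The essential
point of the next lemma is that $\Lambda$ does not depend on the solution.

\begin{lem}
\label{lem barrier}Let $0<\eps\le\frac{1}{4}$ and $0<\varrho\le1$. There is a
constant $\Lambda=\Lambda(\alpha,\eps,\varrho)$ with the following property. Let
$K_{t}$ be a normalized solution such that
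$B_{\varrho}(x_{1})\subset K_{1-\eps}$ for some $x_{1}$ with $|x_{1}|\le1$. Let
$x_{0}\in\R^{n+1}$ and $x_{2}\coloneqq(1-\eps)\,x_{1}+\eps\,x_{0}$. Then there
is a barrier $\tilde s$ on $\Sn\times[0,1]$ with
\begin{gather}
\tilde s-s\le\eps\,\big(8+\langle x_{0},\nu\rangle-s\big)\qquad\text{at }t=0\,,\label{eq bar initial}\\
\frac{\varrho}{4}\le\tilde s-\langle x_{2},\nu\rangle\le\Lambda\qquad\text{for }0\le t\le1\,.\label{eq bar size}
\end{gather}
\end{lem}

\begin{proof}
We set
\[
a\coloneqq\left(\frac{1-2\eps}{1-\eps}\right)^{1+\alpha}\le1-\eps\,,\qquad N\coloneqq\frac{\eps^{-\alpha}}{(1-\eps)\,a}\,.
\]
In this proof, $C$ and $V$ denote constants that depend only on $\alpha$,
$\eps$, and $\varrho$. The construction has two steps.
\begin{enumerate}
\item We find bounded convex bodies $\hat L_{t}\subset K_{t}-x_{1}$ whose inward
speed is at least the minimum of $N$ and the speed prescribed by
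(\ref{eq flow}).\label{it compress}
\item We delay these bodies and add a ball.\label{it add}
\end{enumerate}

\paragraph{(\ref{it compress})}
For $0\le t\le1-\eps$ let $L_{t}=K_{t}-x_{1}$. Its support function is
$\sigma=s-\langle x_{1},\nu\rangle\ge\varrho$. By (\ref{eq F s}),
\begin{equation}
F+1\le\frac{2(\sigma+1)}{\eps}+1\le C\sigma\,.\label{eq F sigma}
\end{equation}
Let $g(\cdot,t)$ be the gauge function of $L_{t}$, that is, the positively
$1$-homogeneous function with $L_{t}=\{g(\cdot,t)\le1\}$. For $V>0$ to be
chosen, define
\[
\delta(t)\coloneqq e^{V(t-1)}\,,\qquad\hat g(x,t)\coloneqq g(x,t)+\delta(t)\,|x|\,,\qquad\hat L_{t}\coloneqq\{\hat g(\cdot,t)\le1\}\,.
\]
These are smooth convex bodies. From $g\le|x|/\varrho$ and $e^{-V}\le\delta\le1$
we obtain
\begin{equation}
B_{\varrho/2}\subset\hat L_{t}\subset L_{t}\cap B_{e^{V}}\,.\label{eq L hat}
\end{equation}

Let $x\in\partial L_{t}$ and $\eta\coloneqq\delta\,|x|$. Then
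$\hat x=x/(1+\eta)$ lies on $\partial\hat L_{t}$, and every point of
$\partial\hat L_{t}$ arises in this way. Quantities with a hat refer to
$\partial\hat L_{t}$ at $\hat x$, and those without to $\partial L_{t}$ at $x$.
We have $Dg(x)=\nu/\sigma$ and $D\hat g(\hat x)=\nu/\sigma+\delta\,x/|x|$. Since
$\hat\sigma=1/|D\hat g(\hat x)|$ and $0<\langle x,\nu\rangle=\sigma\le|x|$, it
follows that
\begin{equation}
\frac{\sigma}{1+\eta}\le\hat\sigma\le\sigma\,.\label{eq sigma hat}
\end{equation}
Moreover $\partial_{t}g(x,t)=F/\sigma$. The inward normal speed of
$\partial\hat L_{t}$ is therefore
\begin{equation}
\hat v=\hat\sigma\,\partial_{t}\hat g(\hat x,t)=\frac{\hat\sigma}{1+\eta}\left(\frac{F}{\sigma}+V\eta\right).\label{eq v hat}
\end{equation}

Next we compare the second fundamental forms $h$ and $\hat h$. If $\hat e$ is
tangent to $\partial\hat L_{t}$ at $\hat x$, then
\[
e\coloneqq\hat e-\langle Dg(x),\hat e\rangle\,x=\hat e+\delta\,\frac{\langle x,\hat e\rangle}{|x|}\,x
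\]
is tangent to $\partial L_{t}$ at $x$. The map $\hat e\mapsto e$ is an
isomorphism of the tangent spaces, and $|e|\le(1+\eta)|\hat e|$. As
$D^{2}g(x)\,x=0$, we have $D^{2}g(x)(\hat e,\hat e)=h(e,e)/\sigma$. Using
$D^{2}\hat g(\hat x)=(1+\eta)D^{2}\hat g(x)$ and $\hat\sigma\le\sigma\le|x|$, we
get for $\hat e\ne0$
\[
0<\hat h(\hat e,\hat e)=\hat\sigma\,D^{2}\hat g(\hat x)(\hat e,\hat e)\le(1+\eta)\left(h(e,e)+\delta\,|\hat e|^{2}\right).
\]
The min-max characterization of eigenvalues shows that
$0<\hat\kappa_{i}\le(1+\eta)^{3}\kappa_{i}+(1+\eta)\,\delta$.

Suppose first that $\eta\le1$. Since $\delta\le\eta/\varrho$, (\ref{eq f}) gives
$f(\hat\kappa)\le f+\eta\,(7f+2/\varrho)$. By the mean value theorem and
(\ref{eq F sigma}),
\[
f(\hat\kappa)^{\alpha}\le F+\alpha\,\eta\,(8f+2/\varrho)^{\alpha}\le F+C\eta\,\sigma\,.
\]
On the other hand, (\ref{eq F sigma}), (\ref{eq sigma hat}), and
(\ref{eq v hat}) give
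\[
\hat v\ge\frac{F+V\eta\,\sigma}{(1+\eta)^{2}}\ge F-2\eta F+\frac{V}{4}\,\eta\,\sigma\ge F+\left(\frac{V}{4}-C\right)\eta\,\sigma\,.
\]
Suppose now that $\eta\ge1$. Then (\ref{eq L hat}) and (\ref{eq v hat}) give
$\hat v\ge\varrho V/4$. We can thus fix $V$ so large that in both cases
\begin{equation}
\hat v\ge\min\{f(\hat\kappa)^{\alpha},N\}\,.\label{eq v min}
\end{equation}

\paragraph{(\ref{it add})}
From now on we regard $\hat\sigma(\nu,t)$ as the support function of
$\hat L_{t}$ and put $\hat r=\nabla^{2}\hat\sigma+\hat\sigma\bar g$. Then
(\ref{eq v min}) reads $-\partial_{t}\hat\sigma\ge\min\{F[\hat r],N\}$. For
$0\le t\le1$ define
\[
\tilde s(\nu,t)\coloneqq(1-\eps)\,\hat\sigma(\nu,a\,t)+\eps\,(8-t)+\langle x_{2},\nu\rangle\,.
\]
With $\hat r$ evaluated at time $a\,t$, we can write
\[
\tilde r=(1-2\eps)\,\frac{1-\eps}{1-2\eps}\,\hat r+2\eps\,\frac{8-t}{2}\,\bar g\,.
\]
Convexity and homogeneity of $F[\cdot]$ imply
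\[
F[\tilde r]\le(1-\eps)\,a\,F[\hat r]+2\eps\,(2/7)^{\alpha}\le(1-\eps)\,a\,F[\hat r]+\eps\,.
\]
Since $\tilde r\ge\eps\bar g$, we also have
$F[\tilde r]\le\eps^{-\alpha}=(1-\eps)\,a\,N$. Together,
\[
F[\tilde r]\le(1-\eps)\,a\,\min\{F[\hat r],N\}+\eps\le-\partial_{t}\tilde s\,,
\]
so $\tilde s$ is a barrier. The inclusions (\ref{eq L hat}) give
(\ref{eq bar initial}), and they give (\ref{eq bar size}) with
$\Lambda=e^{V}+2$.
\end{proof}

\section{A priori estimates\label{sec estimates}}

Fix a solution $(K_{t})_{t\in[0,T)}$. We say that an estimate holds
\emph{eventually} if it holds for all $t$ sufficiently close to $T$. How close
may depend on the solution, but all constants in this section are universal.

The first two estimates are obtained from the following observation. Let
$q\colon[t_{*},T)\to(0,\infty)$ have a positive lower bound on each compact
subinterval. Let $c>0$ and $0<\lambda<1$, and assume that
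\begin{equation}
q(t')\ge\min\{2\,q(t),c\}\qquad\text{whenever }t\ge t_{*}\text{ and }T-t'=\lambda\,(T-t)\,.\label{eq doubling}
\end{equation}
By iteration, $q\ge c$ holds eventually.

\paragraph{Inner ball.}

There is $c_{1}\in(0,1)$ such that, eventually,
\begin{equation}
K_{t}\cap B_{R(t)}\text{ contains a ball of radius }c_{1}R(t)\,.\label{eq inner ball}
\end{equation}

\begin{proof}
Let $q(t)$ be the inradius of $K_{t}\cap B_{R(t)}$ divided by $R(t)$. This
quantity is invariant under rescaling. Put $\lambda=72^{-(1+\alpha)}$. We will
find a universal $\delta_{0}\in(0,1)$ such that every normalized solution
satisfies
\begin{equation}
q(0)\le\delta_{0}\quad\Longrightarrow\quad q(1-\lambda)\ge2\,q(0)\,.\label{eq ib step}
\end{equation}
In any case $q(1-\lambda)\ge\lambda^{2}q(0)$, by (\ref{eq F s}). So
(\ref{eq doubling}) holds with $t_{*}=T/2$ and $c=\lambda^{2}\delta_{0}$, and
(\ref{eq inner ball}) follows.

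Let $\delta=q(0)$ be small and $w\coloneqq2(n+1)\delta$. By John's theorem,
$K_{0}\cap B_{1}$ has width at most $w$ in some direction, and it contains the
origin. In suitable coordinates $x=(y,z)\in\R^{n}\times\R$ it therefore lies in
$\{|z|\le w\}$. Let $Z=\{|y|\le\frac{1}{2}\}$. The convex set $K_{0}\cap Z$
contains the origin and misses $\partial B_{1}$, so it lies in $B_{1}$.
Consequently,
\[
K_{t}\cap Z\subset\{|z|\le w\}\qquad\text{for }0\le t<1\,.
\]

We claim that $K_{1-\lambda}$ meets every line $\{y=p\}$ with
$|p|\le\frac{1}{8}$. Suppose that it misses one of them. For
$t\in[1-\lambda,1)$ consider
\[
G(y,z)\coloneqq|y-p|-\frac{z^{2}}{w}\,,\qquad m(t)\coloneqq\min_{K_{t}\cap Z}G\in\left[-w,\tfrac{1}{8}\right].
\]
On $K_{t}\cap Z$ the function $G$ is smooth and $1\le|DG|\le\sqrt{5}$. On
$K_{t}\cap\partial Z$ we have $G\ge\frac{3}{8}-w>\frac{1}{8}$. So every minimum
point lies on $M_{t}$ and in the interior of $Z$. At such a point,
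$\nu=-DG/|DG|$, and $D^{2}G(e,e)+|DG|\,h(e,e)\ge0$ for all tangent vectors $e$.
For the unit tangent vector
\[
e=\frac{1}{|DG|}\left(\frac{2z}{w}\,\frac{y-p}{|y-p|},\,1\right)
\]
we have $D^{2}G(e,e)=-2/(w\,|DG|^{2})$. Hence $\kappa_{n}\ge1/(6w)$, and
$F\ge(6nw)^{-\alpha}$ by (\ref{eq f}). Along the normal motion $G$ increases at
the rate $F\,|DG|$. Thus $m'\ge(6nw)^{-\alpha}$ almost everywhere in
$[1-\lambda,1)$. This forces $\lambda\le(6nw)^{\alpha}$, which is false for
small $\delta$. The claim follows.

For $0\le t\le1-\lambda$, the part of $K_{t}$ over $\{|y|\le\frac{1}{8}\}$ is
therefore of the form $\{u^{-}(y,t)\le z\le u^{+}(y,t)\}$, with
$|u^{\pm}|\le w$, $u^{+}$ concave, and $u^{-}$ convex. On
$\{|y|\le\frac{1}{16}\}$ these functions are smooth and satisfy
$|Du^{\pm}|\le32w$. The length of the vertical chords of $K_{0}$ is a concave
function on the projection of $K_{0}$. It is at least $2\delta$ at some $y_{0}$
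with $|y_{0}|\le1$, and it is non-negative at $-y_{0}/8$. Hence
\begin{equation}
u^{+}(0,0)-u^{-}(0,0)\ge\frac{2\delta}{9}\,.\label{eq chord}
\end{equation}

Let $\eta=\frac{1}{72(n+1)}$, so that $\eta w=\delta/36$, and let $A=512/\eta$.
On $\{|y|\le\frac{1}{16}\}\times[0,1-\lambda]$ we compare $u^{+}$ with
\[
\underline{u}(y,t)\coloneqq u^{+}(0,0)-\eta w-Aw\,|y|^{2}-2\,(2Aw)^{\alpha}\,t\,.
\]
The gradient bound gives $\underline{u}<u^{+}$ at $t=0$. For $|y|=\frac{1}{16}$
we have $\underline{u}<-w\le u^{+}$. At a first point of contact,
$D^{2}u^{+}\ge-2Aw$, so $\kappa_{n}\le2Aw$. This would imply
\[
\partial_{t}u^{+}=-\sqrt{1+|Du^{+}|^{2}}\,F>-2\,(2Aw)^{\alpha}=\partial_{t}\underline{u}\,,
\]
which is impossible. Hence $u^{+}>\underline{u}$. Because $\alpha>1$, we have
$2(2Aw)^{\alpha}\le\delta/36$ for small $\delta$. So $u^{+}(0,\cdot)$ decreases
by at most $\delta/18$ on $[0,1-\lambda]$. Likewise, $u^{-}(0,\cdot)$ increases
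by at most $\delta/18$.

By (\ref{eq chord}), the chord of $K_{1-\lambda}$ over $y=0$ has length at least
$\delta/9$. Since $|Du^{\pm}|\le1$, the ball of radius $\delta/36$ about its
midpoint lies in $K_{1-\lambda}$. For small $\delta$ it also lies in
$B_{1/72}=B_{R(1-\lambda)}$. Thus $q(1-\lambda)\ge72\cdot\delta/36$, which is
(\ref{eq ib step}).
\end{proof}

\paragraph{Localized lower curvature bound.}

Let $C_{1}\coloneqq64/c_{1}$. For a normalized solution and $\mu>0$ we consider
the following property:
\begin{equation}
\text{there is }x_{0}\in B_{C_{1}}\text{ such that}\quad\kappa_{1}\ge\mu\,\big(8+\langle x_{0},\nu\rangle-s\big)\quad\text{on }\Sn\times\{0\}\,.\label{eq P}
\end{equation}
There is a universal $\mu_{0}>0$ such that, for all $t_{0}$ sufficiently close
to $T$, the rescaling at $t_{0}$ satisfies (\ref{eq P}) with $\mu=\mu_{0}$.

\begin{proof}
Since $\alpha>1$, we can fix a universal $\eps\in(0,\frac{1}{4}]$ with
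\begin{equation}
\eps^{\frac{\alpha}{1+\alpha}}\,C_{1}\le1\qquad\text{and}\qquad\frac{c_{1}^{2}}{4096}\,\eps^{-\frac{\alpha-1}{\alpha+1}}\ge2\,.\label{eq eps}
\end{equation}
We put
\[
\varrho\coloneqq c_{1}\,\eps^{\frac{1}{1+\alpha}}\,,\qquad R_{1}\coloneqq\frac{\varrho}{32}\,,\qquad\lambda\coloneqq R_{1}^{1+\alpha}\,.
\]
Choose $t_{*}\ge T/2$ such that (\ref{eq inner ball}) holds on $[t_{*},T)$.
Consider the rescaling at some $t_{0}\ge t_{*}$, and suppose that it satisfies
(\ref{eq P}) with some $\mu\le\mu_{0}$. The number $\mu_{0}\le\frac{1}{2}$ will
be chosen below.

By (\ref{eq inner ball}), $K_{1-\eps}$ contains a ball $B_{\varrho}(x_{1})$ with
$|x_{1}|\le\eps^{1/(1+\alpha)}$. We apply Lemma \ref{lem barrier} with the point
$x_{0}$ from (\ref{eq P}). This yields $\tilde s$, $x_{2}$, and a universal
constant $\Lambda$. The first condition in (\ref{eq eps}) gives
\begin{equation}
|x_{2}|\le\eps^{\frac{1}{1+\alpha}}+\eps\,C_{1}\le2\,\eps^{\frac{1}{1+\alpha}}=C_{1}R_{1}\,.\label{eq x2}
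\end{equation}
In particular $\tilde s\le\Lambda+2$. We claim that
\[
\varphi\coloneqq\frac{\mu}{\eps}\,\frac{2-t}{4}\,(\tilde s-s)<\kappa_{1}\qquad\text{on }\Sn\times[0,1-\lambda]\,.
\]
At $t=0$ this follows from (\ref{eq bar initial}), (\ref{eq P}), and
$\kappa_{1}>0$. At a first point of contact we have $\varphi=\kappa_{1}>0$, and
therefore $0<s<\tilde s\le\Lambda+2$. Together with (\ref{eq F s}) this gives
\[
F\le\frac{2(\Lambda+2)}{\lambda}\,,\qquad\varphi\le\frac{\mu_{0}\,(\Lambda+2)}{\eps}
\]
at that point. We fix $\mu_{0}$ so small that these bounds imply
$(\alpha-1)F\varphi<\frac{1}{2}$. But parts (iii) and (ii) of Lemma
\ref{lem evol} give
\[
-(\alpha-1)\,F\varphi^{2}\le\LL\varphi\le-\frac{\varphi}{2-t}\le-\frac{\varphi}{2}\,,
\]
a contradiction. This proves the claim.

At time $1-\lambda$ we have $R=R_{1}$. The claim, $\kappa_{1}>0$, and
(\ref{eq bar size}) with $\varrho/4=8R_{1}$ show that at this time
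\[
R_{1}\kappa_{1}\ge\frac{\mu R_{1}}{4\eps}\,(\tilde s-s)\ge\frac{\mu R_{1}^{2}}{4\eps}\left(8+\Big\langle\frac{x_{2}}{R_{1}},\nu\Big\rangle-\frac{s}{R_{1}}\right).
\]
Here $R_{1}^{2}/(4\eps)\ge2$ by (\ref{eq eps}), and $|x_{2}/R_{1}|\le C_{1}$ by
(\ref{eq x2}). Since $\kappa_{1}>0$, property (\ref{eq P}) persists when $\mu$
is decreased. So the rescaling at the time $t'$ with
$T-t'=\lambda\,(T-t_{0})$ satisfies (\ref{eq P}) with $2\mu$.

Finally, let $q(t_{0})$ be the largest $\mu\in(0,1]$ for which the rescaling at
$t_{0}$ satisfies (\ref{eq P}). Taking $x_{0}=0$ shows that $q$ has a positive
lower bound on compact intervals. We have proven (\ref{eq doubling}) with
$c=\mu_{0}$.
\end{proof}

\paragraph{Diameter bound.}

There is $C_{2}\ge1$ such that, eventually,
\begin{equation}
K_{t}\subset B_{C_{2}R(t)}\,.\label{eq diameter}
\end{equation}

\begin{proof}
Consider a normalized solution that satisfies (\ref{eq P}) with $\mu=\mu_{0}$.
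We work at time $0$ and put $u\coloneqq s-\langle x_{0},\nu\rangle\ge-C_{1}$.
Where $u\le7$, we have $\kappa_{1}\ge\mu_{0}$ and hence
\[
\nabla^{2}u=r-u\,\bar g\le N\bar g\,,\qquad N\coloneqq\mu_{0}^{-1}+C_{1}\,.
\]
Let $u(\nu)\le6$ and $p=|\nabla u(\nu)|>0$. Follow the unit speed geodesic from
$\nu$ in the direction of $-\nabla u$. As long as $u\le7$, the value of $u$
after the length $\vartheta$ is at most
$6-p\,\vartheta+\frac{N}{2}\vartheta^{2}$. By continuity, this remains true up
to $\vartheta=p/N$. It follows that $p^{2}\le2N(6+C_{1})$. Since
$X-x_{0}=u\,\nu+\nabla u$, there is a universal $C$ such that
\begin{equation}
u(\nu)\le6\quad\Longrightarrow\quad|X(\nu)-x_{0}|\le C\,.\label{eq near}
\end{equation}

Let $\ell\coloneqq C+C_{1}+3$ and $C_{2}\coloneqq\ell\,(C_{1}+2)$. Suppose that
$C_{2}\,e\in K_{0}$ for a unit vector $e$. Let $d$ be the minimum of
$u-\ell\,\langle e,\cdot\rangle$ on $\Sn$, and let it be attained at $\nu$. This
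function is the support function of $K_{0}-x_{0}-\ell e$. So $d\le2$ by
(\ref{eq no ball}), and $d\ge-C_{1}$ because $\ell e\in K_{0}$. Its gradient
vanishes at $\nu$, which means that $X(\nu)-x_{0}-\ell e=d\,\nu$. Therefore
\[
|X(\nu)-x_{0}|\ge\ell-C_{1}-2>C\,.
\]
On the other hand, $C_{2}\langle e,\nu\rangle\le s(\nu)\le u(\nu)+C_{1}$, so
\[
u(\nu)=d+\ell\,\langle e,\nu\rangle\le2+\frac{u(\nu)+C_{1}}{C_{1}+2}\,.
\]
This implies $u(\nu)\le6$ and contradicts (\ref{eq near}). Thus the convex set
$K_{0}$, which contains the origin, misses $\partial B_{C_{2}}$.
\end{proof}

\paragraph{Upper curvature bound.}

There is $C_{3}\ge1$ such that, eventually,
\begin{equation}
F\le2C_{2}\,R^{-\alpha}\qquad\text{and}\qquad\kappa_{n}\le C_{3}\,R^{-1}\,.\label{eq upper}
\end{equation}

\begin{proof}
The first inequality follows from (\ref{eq F s}) and (\ref{eq diameter}). The
second then follows from (\ref{eq f}).
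\end{proof}

\paragraph{Distance to the final point.}

Eventually,
\begin{equation}
s\ge C_{3}^{-1}R\,.\label{eq s lower}
\end{equation}

\begin{proof}
Let (\ref{eq upper}) hold at time $t_{0}$, and put $\varrho=R(t_{0})/C_{3}$.
Then $r\ge\varrho\,\bar g$, so $s(\cdot,t_{0})-\varrho$ is the support function
of a compact convex set $K'$, and $K_{t_{0}}=K'+B_{\varrho}$. Fix $e\in\Sn$ and
let $\lambda=s(e,t_{0})-\varrho$. The reflection in the hyperplane
$\{\langle x,e\rangle=\lambda\}$ is
$x^{*}=x+2(\lambda-\langle x,e\rangle)\,e$. Let $s^{*}(\cdot,t)$ be the support
function of the reflected body $K_{t}^{*}$. It also solves (\ref{eq flow s}).

For $x\in K'$ we have $\langle x,e\rangle\le\lambda$, and hence
$\langle x^{*},\nu\rangle\ge\langle x,\nu\rangle$ if $\langle\nu,e\rangle\ge0$.
So $s\le s^{*}$ on the hemisphere $\{\langle\nu,e\rangle\ge0\}$ at time $t_{0}$.
On the boundary of this hemisphere, $s=s^{*}$ at all times. By the comparison
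principle, $s(e,t)\le s^{*}(e,t)$ for all $t\in[t_{0},T)$. In the limit $t\to T$
this becomes $0\le2\lambda$, that is, $s(e,t_{0})\ge\varrho$.
\end{proof}

\paragraph{Lower bound on the speed.}

There is $c_{2}>0$ such that, eventually,
\begin{equation}
F\ge c_{2}\,R^{-\alpha}\,.\label{eq F lower}
\end{equation}

\begin{proof}
For $t$ close to $T$, define $t_{0}<t$ by $R(t_{0})=2C_{2}C_{3}R(t)$. By
(\ref{eq s lower}), (\ref{eq diameter}), and (\ref{eq harnack}),
\[
C_{2}R(t)\le s(\nu,t_{0})-s(\nu,t)\le2\,(t-t_{0})\,F(\nu,t)\le2\,\big(2C_{2}C_{3}R(t)\big)^{1+\alpha}F(\nu,t)\,.\qedhere
\]
\end{proof}

\section{The final singularity\label{sec final}}

With the time variable $\tau=-\log R(t)$, the rescaled support function
$\bar s=s/R$ satisfies
\begin{equation}
\partial_{\tau}\bar s=\bar s-(1+\alpha)\,F[\nabla^{2}\bar s+\bar s\,\bar g]\,.\label{eq rescaled}
\end{equation}

\begin{thmbis}{thm intro}
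\label{thm main}Let $n\ge2$ and $\alpha>1$. There is a constant $C=C(n,\alpha)$
with the following property. Let $f$ be a convex curvature function, and let
$M_{t}=\partial K_{t}$ be a smooth, closed, strictly convex solution of
(\ref{eq flow}) that shrinks to the origin at time $T$. Then there is $t_{*}<T$
such that, for $t_{*}\le t<T$,
\begin{equation}
B_{R(t)/C}\subset K_{t}\subset B_{CR(t)}\qquad\text{and}\qquad\frac{1}{CR(t)}\le\kappa_{1}\le\kappa_{n}\le\frac{C}{R(t)}\quad\text{on }M_{t}\,.\label{eq main}
\end{equation}
All derivatives of $\bar s$ remain bounded as $\tau\to\infty$. Every sequence
$\tau_{j}\to\infty$ has a subsequence along which
$\bar s(\cdot,\tau_{j}+\cdot)$ converges in
$C_{\mathrm{loc}}^{\infty}(\Sn\times\R)$ to a solution of (\ref{eq rescaled})
whose values and principal curvatures lie in $[C^{-1},C]$.
\end{thmbis}

\begin{rem}
The limits correspond to closed ancient solutions of (\ref{eq flow}) that
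satisfy (\ref{eq main}) at all times. Convergence to round points for all
initial data would follow if such ancient solutions were known to be shrinking
spheres. This is known for self-similar solutions \cite{GLW}. We do not prove it
in general.
\end{rem}

\begin{proof}
By (\ref{eq diameter}), (\ref{eq upper}), and (\ref{eq s lower}), the only part
of (\ref{eq main}) still to be shown is the lower bound for $\kappa_{1}$. Let
(\ref{eq upper}) and (\ref{eq F lower}) hold on $[t_{0},T)$. Put
\[
Z(t)\coloneqq Z_{0}+C_{4}\,R(t)^{1-\alpha}\,,\qquad Z_{0}\coloneqq\max_{M_{t_{0}}}\frac{F}{\kappa_{1}}\,,\qquad C_{4}\coloneqq5\,(1+\alpha)\,C_{2}^{2}\,.
\]
Then $Z'=5(\alpha-1)\,C_{2}^{2}R^{-2\alpha}>(\alpha-1)F^{2}$. The function
$\varphi=F/Z$ is less than $\kappa_{1}$ at time $t_{0}$, and Lemma
\ref{lem evol}~(i) gives
\[
\LL\varphi=-\frac{Z'F}{Z^{2}}<-(\alpha-1)\,F\varphi^{2}\,.
\]
By Lemma \ref{lem evol}~(iii), $\varphi$ never touches $\kappa_{1}$. Eventually
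$Z\le2C_{4}R^{1-\alpha}$, and then (\ref{eq F lower}) yields
$\kappa_{1}\ge c_{2}/(2C_{4}R)$. This proves (\ref{eq main}).

By (\ref{eq main}), $\bar s$ is bounded in $C^{2}(\Sn)$, and (\ref{eq rescaled})
is uniformly parabolic along $\bar s$. Its right-hand side is concave in
$\nabla^{2}\bar s$. The Evans--Krylov and Schauder estimates bound all
derivatives of $\bar s$, and the Arzel\`a--Ascoli theorem provides the limits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm sym}]
We use strong unique continuation in the following form \cite{AV,EFV}. If $\xi$
is a smooth solution of a linear, uniformly parabolic equation with smooth
coefficients on $\Sn$, and if $\xi(\cdot,\tau_{0})$ vanishes to infinite order
at one point, then $\xi(\cdot,\tau_{0})\equiv0$.

The group fixes the final point, so $\bar s$ is invariant. The space of orbits
in $\Sn$ is an interval $[0,d]$, parametrized by the distance $\vartheta$ from a
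singular orbit. Smooth invariant functions are smooth functions of $\vartheta$
that are even at $\vartheta=0$. The function
$\xi(\vartheta,\tau)\coloneqq\partial_{\tau}\bar s$ solves the linearization of
(\ref{eq rescaled}), which has the form
\begin{equation}
\partial_{\tau}\xi=a^{kl}\,\nabla_{k}\nabla_{l}\xi+c\,\xi\label{eq xi}
\end{equation}
with smooth coefficients and $(a^{kl})$ positive definite.

We first show that $\bar s(0,\tau)$ converges. Fix a time $\tau_{0}$ after the
initial time. If $\xi(\cdot,\tau_{0})\equiv0$, then $\bar s$ is stationary.
Otherwise $\xi(\cdot,\tau_{0})$ has finitely many zeros in $[0,d]$, since an
accumulation point would be a zero of infinite order. Suppose that
$\xi(0,\tau_{1}),\dots,\xi(0,\tau_{m})$ are non-zero and alternate in sign,
where $\tau_{0}<\tau_{1}<\dots<\tau_{m}$. By the maximum principle on $\Sn$,
each $(0,\tau_{i})$ is joined to some $(\vartheta_{i},\tau_{0})$ by a path in
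$[0,d]\times[\tau_{0},\tau_{i}]$ on which $\xi$ does not vanish. Consecutive
paths carry opposite signs, so they are disjoint. In a rectangle this forces
$\vartheta_{1}<\dots<\vartheta_{m}$. Hence $\xi(\cdot,\tau_{0})$ has at least
$m-1$ zeros, and $m$ is bounded. Thus $\bar s(0,\tau)$ is eventually monotone.
Being bounded, it converges.

Now let $\bar s_{\infty}$ be any limit as in Theorem \ref{thm main}. Then
$\xi_{\infty}=\partial_{\tau}\bar s_{\infty}$ solves an equation of the form
(\ref{eq xi}), and $\xi_{\infty}(0,\tau)=0$ for all $\tau$. Suppose that not all
Taylor coefficients of $\xi_{\infty}$ at $\vartheta=0$ vanish identically in
$\tau$. Then $\xi_{\infty}=\beta(\tau)\,\vartheta^{2j}+O(\vartheta^{2j+2})$ with
$j\ge1$ and $\beta\not\equiv0$. Near the singular orbit,
$\vartheta\,\nabla^{2}\vartheta=\Pi+o(1)$ with an orthogonal projection $\Pi$.
Therefore
\[
a^{kl}\,\nabla_{k}\nabla_{l}\xi_{\infty}=2j\,\beta\,\vartheta^{2j-2}\,a^{kl}\big((2j-1)\,\nabla_{k}\vartheta\,\nabla_{l}\vartheta+\Pi_{kl}\big)+o(\vartheta^{2j-2})\,,
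\]
while the other terms in (\ref{eq xi}) are $O(\vartheta^{2j})$. By ellipticity
$\beta\equiv0$, a contradiction. So $\xi_{\infty}(\cdot,\tau)$ vanishes to
infinite order on the singular orbit for every $\tau$, and
$\xi_{\infty}\equiv0$.

Hence $\bar s_{\infty}$ describes a closed, strictly convex hypersurface with
$\langle X,\nu\rangle=(1+\alpha)f^{\alpha}$. For inverse concave $f$ and
$\alpha>1$, every such hypersurface is a round sphere \cite{GLW}. It follows
that $\bar s_{\infty}\equiv(1+\alpha)^{1/(1+\alpha)}$. Since the limit does not
depend on the sequence, $\bar s(\cdot,\tau)$ converges smoothly to this
constant.
\end{proof}

\end{document}
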